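\documentclass{amsart}
\usepackage{amssymb,mathrsfs,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Sol}{\mathbb{S}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\rmq}{\mathrm{q}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\conn}{\operatorname{Conn}}
\newcommand{\pic}{\underline{\operatorname{Pic}}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\gal}{\operatorname{Gal}}
\newcommand{\br}{\operatorname{Br}}
\newcommand{\iso}{/\mathord{\sim}}

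\begin{document}

\title{The section conjecture for the de Rham fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Each rational point of a hyperbolic curve in characteristic $0$ gives a fibre functor on the Tannakian category of its connections. For connections with finite monodromy, the assertion that there are no other fibre functors is Grothendieck's section conjecture. We study the same assertion for all connections.

Over $p$-adic fields, we prove that every fibre functor agrees with that of a unique rational point on all finitely generated subcategories, although not always globally. This fails over every finitely generated field which is not a totally imaginary number field. Over number fields, the Galois sections which extend to all connections are exactly the Selmer sections.
\end{abstract}

\maketitle

\section{Introduction}

All fields have characteristic $0$. By a variety we mean a smooth projective one which is geometrically connected, and by a hyperbolic curve a variety of dimension $1$ and genus at least $2$.

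\subsection{The section conjecture}

Let $X$ be a variety over $k$. A \emph{Galois section} of $X$ is a $\pi_1(X_{\bar k})$-conjugacy class of splittings of $\pi_1(X)\to\gal(\bar k/k)$. Write $\cS^{\et}_X$ for the set of Galois sections, and call one \emph{geometric} if it comes from a rational point. Grothendieck conjectured that $X(k)\to\cS^{\et}_X$ is bijective for hyperbolic curves over finitely generated fields \cite{Gro97}. Over these fields and over $p$-adic ones, the map is injective for hyperbolic curves and for torsors under abelian varieties \cite[Proposition 73]{Sti13}.

H.~Esnault and P.~H.~Hai identified $\cS^{\et}_X$ with the set of isomorphism classes of $k$-valued fibre functors on the category of connections with \emph{finite} monodromy \cite{EH08}. The conjecture thus says that each such functor takes the fibre at a rational point.

\subsection{The de Rham section conjecture}

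Finite connections are a small part of the Tannakian category $\conn(X)$ of all vector bundles with an integrable connection, whose dual is the de Rham fundamental group. A point $x\in X(k)$ still defines a fibre functor $\omega_x$ on $\conn(X)$.

Two fibre functors can be compared globally, or on one finitely generated subcategory at a time. Following G.~Bresciani's notion of quasi-section \cite[Definition 2.4]{Bre24}, define a \emph{de Rham section} to be a compatible family of isomorphism classes of $k$-valued fibre functors on the Tannakian subcategories $\langle V\rangle$, for $V\in\conn(X)$. Writing $\cS^{\dR}_X$ for the set of de Rham sections, we have maps
\[X(k)\to\cS^{\dR}_X\to\cS^{\et}_X.\]

\begin{question}\label{q:main}
Let $X$ be a hyperbolic curve over a $p$-adic or finitely generated field $k$.
\begin{enumerate}[(a)]
\item Is every $k$-valued fibre functor on $\conn(X)$ isomorphic to some $\omega_x$?
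\item Is $X(k)\to\cS^{\dR}_X$ bijective?
\end{enumerate}
\end{question}

We call (b) the de Rham section conjecture for $X$. We have not found it stated in print.

\subsection{Main results}

Over $p$-adic fields, the answer to (b) is positive.

\begin{theorem}\label{thm:padic}
Let $k$ be a finite extension of $\QQ_p$, and $X$ either a hyperbolic curve or a torsor under an abelian variety over $k$. Then $X(k)\to\cS^{\dR}_X$ is bijective.
\end{theorem}

The answer to (a) is negative as soon as there is a rational point.

\begin{theorem}\label{thm:exotic}
Let $X$ be a hyperbolic curve over a $p$-adic or finitely generated field $k$, and $x\in X(k)$. There are at least $2^{\aleph_0}$ isomorphism classes of $k$-valued fibre functors on $\conn(X)$ with the same de Rham section as $\omega_x$. Only one of them comes from a rational point.
\end{theorem}

A Galois section over a number field is \emph{Selmer} if it becomes geometric over every non-archimedean completion.

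\begin{theorem}\label{thm:nf}
Let $X$ be a hyperbolic curve over a number field $k$, and $s\in\cS^{\et}_X$. The following are equivalent.
\begin{enumerate}
\item $s$ is Selmer.
\item $s$ lifts to $\cS^{\dR}_X$.
\item $s$ extends to a $k$-valued fibre functor on $\conn(X)$.
\end{enumerate}
If $k$ is totally imaginary, the lift in {\rm(2)} is unique.
\end{theorem}

\subsection{A link with Serre's Conjecture II}

Uniqueness depends on a property of the base field alone. Say that $k$ is a \emph{Kneser field} if $\HH^1(k,G)$ is trivial for every simply connected semisimple group $G$ over $k$. Serre's Conjecture II predicts that this holds in cohomological dimension $\le 2$ \cite[III.3.1]{Ser97}. It holds for $p$-adic fields and totally imaginary number fields by theorems of Kneser, Harder and Chernousov \cite[Theorems 6.4, 6.6]{PR94}.

\begin{theorem}\label{thm:kneser}
Let $X$ be a hyperbolic curve over any field $k$, with $X(k)\neq\emptyset$. Then $\cS^{\dR}_X\to\cS^{\et}_X$ is injective if and only if $k$ is a Kneser field.
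\end{theorem}

\begin{corollary}\label{cor:fg}
Let $k$ be a finitely generated field which is not a totally imaginary number field. The de Rham section conjecture fails for every hyperbolic curve over $k$ with a rational point.
\end{corollary}

\subsection{Earlier work, and what remains open}

The closest results are those of Bresciani, who proved the analogues of Theorem~\ref{thm:padic} and of the equivalence $(1)\Leftrightarrow(2)$ in Theorem~\ref{thm:nf} for the toric fundamental group \cite{Bre24}. We use his results as Theorems~\ref{thm:bre-local} and~\ref{thm:bre-global} below. We also take from \cite{Bre24} the idea of killing $\HH^1$ of a torus by an isogeny, the use of solenoids to separate sections from quasi-sections, and the passage from a number field to a completion through its algebraic subextensions. What is new here is the treatment of monodromy groups with non-abelian identity component. They are responsible for Theorem~\ref{thm:kneser} and Corollary~\ref{cor:fg}, which have no toric counterpart.

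A proof of Grothendieck's conjecture over $p$-adic fields has been announced in \cite{Ope26}. It concerns finite connections, and we do not use it. Together with Theorem~\ref{thm:nf}, it implies that every Galois section of a hyperbolic curve over a number field extends to $\conn(X)$.

We do not settle Question~\ref{q:main}(b) over totally imaginary number fields. There, Theorem~\ref{thm:nf} shows that it is equivalent to the open assertion that Selmer sections are geometric. Over the other finitely generated fields, our counterexamples require a rational point.

\subsection{Notation and conventions}

Gerbes are affine gerbes over $k$, as in \cite{BV19}. A gerbe is \emph{algebraic} if it is of finite type. A morphism of gerbes is \emph{locally full} if it is faithfully flat on automorphism groups.

If $\Pi=\varprojlim\Gamma_i$ with $\Gamma_i$ algebraic, we write $\Pi(k)_{\rmq}=\varprojlim(\Gamma_i(k)\iso)$ for the set of quasi-sections. Every morphism from $\Pi$ to an algebraic gerbe factors through some $\Gamma_i$, so $\Pi(k)_{\rmq}$ is functorial in $\Pi$. Torsors are fpqc torsors, and semisimple groups are connected.

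\section{The de Rham fundamental gerbe}

\subsection{Flat morphisms}

Let $X$ be a variety over $k$, and $X_{\dR}$ the functor $S\mapsto X(S_{\rm red})$ on affine $k$-schemes. Vector bundles on $X_{\dR}$ are the objects of $\conn(X)$ \cite{Gro68}. A \emph{flat morphism} from $X$ to a gerbe $\Gamma$ will mean a morphism $X_{\dR}\to\Gamma$. For $\Gamma=BG$, this is a $G$-torsor with an integrable connection.

Let $\Pi^{\dR}_X$ be the gerbe of fibre functors on $\conn(X)$. By Tannaka duality \cite{Del90}, flat morphisms from $X$ to $\Gamma$ correspond to morphisms $\Pi^{\dR}_X\to\Gamma$. Write $\Pi_V$ for the algebraic gerbe of fibre functors on $\langle V\rangle$, and $V\le V'$ if $V\in\langle V'\rangle$. Then
\[\Pi^{\dR}_X=\varprojlim_V\Pi_V,\qquad \cS^{\dR}_X=\Pi^{\dR}_X(k)_{\rmq}.\]

Let $\Phi_V$ be the finite \'etale gerbe obtained from $\Pi_V$ by dividing its automorphism groups by their identity components. Morphisms to a finite \'etale gerbe are insensitive to nilpotents, so they are the same for $X$ and $X_{\dR}$. Hence $\varprojlim\Phi_V$ is the \'etale fundamental gerbe $\Pi^{\et}_X$. We have
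\[\cS^{\et}_X=\Pi^{\et}_X(k)\iso=\Pi^{\et}_X(k)_{\rmq}\]
by \cite[Proposition 9.3]{BV15} and \cite[Lemma 2.5]{Bre24}. This defines the map $\cS^{\dR}_X\to\cS^{\et}_X$.

\subsection{The fibre over a Galois section}\label{sect:fibre}

Fix $s:\spec k\to\Pi^{\et}_X$, and set
\[X_V=X\times_{\Phi_V}\spec k,\qquad \Pi_{V,s}=\Pi_V\times_{\Phi_V}\spec k,\qquad \Pi_s=\varprojlim_V\Pi_{V,s}.\]
The gerbe $\Pi_{V,s}$ is algebraic with connected automorphism groups, and it receives a flat morphism from $X_V$.

An \emph{\'etale neighbourhood} of $s$ is a geometrically connected finite \'etale cover of $X$ with a lift of $s$. Each $X_V$ is one. Its fundamental group is generated by the image of $s$ and an open normal subgroup of $\pi_1(X_{\bar k})$, and these subgroups are cofinal as $V$ varies. The $X_V$ are therefore cofinal among the \'etale neighbourhoods of $s$. This remains true after any extension of $k$, because the geometric fundamental group does not change.

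Since $\varprojlim X_V=X\times_{\Pi^{\et}_X}\spec k$, the section $s$ is geometric if and only if $\varprojlim X_V(k)\neq\emptyset$.

\begin{lemma}\label{lem:fibre}
The fibre of $\cS^{\dR}_X\to\cS^{\et}_X$ over $s$ is the image of $\Pi_s(k)_{\rmq}$.
\end{lemma}

\begin{proof}
The image is clearly contained in the fibre. Conversely, let $(\xi_V)_V$ be a de Rham section over $s$. A lift of $\xi_V$ to $\Pi_{V,s}$ is an isomorphism between the images of $\xi_V$ and $s$ in the finite gerbe $\Phi_V$. The classes of such lifts thus form a finite non-empty set, and the projective limit of these sets is non-empty.
\end{proof}

\begin{lemma}\label{lem:tower}
We have $\Pi^{\dR}_{X_V}=\Pi^{\dR}_X\times_{\Phi_V}\spec k$. In particular $\Pi_s=\varprojlim_V\Pi^{\dR}_{X_V}$, and a flat morphism from some $X_V$ to a gerbe $\Gamma$ induces a morphism $\Pi_s\to\Gamma$.
\end{lemma}

\begin{proof}
The fibre product $P$ is a gerbe because $\Pi^{\dR}_X\to\Phi_V$ is locally full. It is finite \'etale over $\Pi^{\dR}_X$, and it is the relative spectrum of the algebra $A=f_*\cO_{X_V}\in\conn(X)$, where $f:X_V\to X$ is the projection. Vector bundles on $P$ are thus $A$-modules in $\conn(X)$. Since $f$ is finite \'etale, $f_*$ identifies these with the objects of $\conn(X_V)$.
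\end{proof}

\section{Central isogenies}

The groups occurring in $\Pi_{V,s}$ may have many torsors. We show that, on the whole tower, only the torsors under their simply connected covers matter.

\begin{definition}
A variety $X$ is \emph{$2$-aspherical} if $\varinjlim_Y\HH^2(Y,\ZZ/n)=0$ for every $n\ge1$, where $Y$ runs through the pointed connected finite \'etale covers of $X_{\bar k}$.
\end{definition}

A curve of positive genus is $2$-aspherical, because a cover of degree $n$ kills $\HH^2(-,\ZZ/n)$. So is a torsor under an abelian variety, because multiplication by $n$ does the same.

\begin{lemma}\label{lem:h2}
Let $X$ be $2$-aspherical, $s$ a Galois section and $Z$ a finite commutative group scheme over $k$. Then $\HH^2(k,Z)\to\varinjlim_V\HH^2(X_V,Z)$ is an isomorphism.
\end{lemma}

\begin{proof}
The group $\varinjlim_V\HH^i(X_{V,\bar k},Z)$ is $Z(\bar k)$ for $i=0$. It vanishes for $i=1$ because the $X_{V,\bar k}$ are cofinal among finite \'etale covers, and for $i=2$ by hypothesis. Now apply the Hochschild--Serre spectral sequence.
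\end{proof}

\begin{proposition}\label{prop:isogeny}
Let $X$ be $2$-aspherical and $s$ a Galois section. For every $V$, there exist $V'\ge V$ and a simply connected semisimple group $S$ over $k$ such that the image of
\[\Pi_{V',s}(k)\to\Pi_{V,s}(k)\iso\]
has cardinality at most $|\HH^1(k,S)|$.
\end{proposition}

\begin{proof}
We may assume that $\Pi_{V,s}$ has a rational point, so that $\Pi_{V,s}=BH$ with $H$ connected. Let $G$ be the quotient of $H$ by its unipotent radical. Unipotent groups have trivial $\HH^1$ in characteristic $0$, so by twisting $\HH^1(k,H)\to\HH^1(k,G)$ is injective. It is thus enough to bound the image in $\HH^1(k,G)$.

Let $G^{\rm sc}$ be the simply connected cover of the derived group of $G$, and $T$ the connected centre of $G$. Let $n$ be the degree of a finite splitting field of $T$. By Hilbert's Theorem 90 and corestriction, $n$ kills $\HH^1(k,T)$. Consider the central isogeny
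\[\rho:G'=G^{\rm sc}\times T\to G,\qquad (g,t)\mapsto g\,t^n,\]
and let $Z$ be its kernel. Then $BG'\to BG$ is a relative gerbe banded by $Z$, and its pullback to $X_V$ has a class $o\in\HH^2(X_V,Z)$. By Lemma~\ref{lem:h2}, there are $W\ge V$ and $c\in\HH^2(k,Z)$ such that $o$ and $c$ agree on $X_W$.

Let $\Gamma\to BG$ be the contracted product of $BG'\to BG$ with the pullback of a $Z$-gerbe over $k$ of class $-c$. Then $\Gamma$ is an algebraic gerbe over $k$, and over $\bar k$ the morphism $\Gamma\to BG$ becomes isomorphic to $BG'\to BG$. By the choice of $c$, the morphism $X_W\to BG$ lifts to $\Gamma$.

This lift extends to $(X_W)_{\dR}$. Indeed, a morphism $U\to(X_W)_{\dR}$ gives a $Z$-gerbe $U\times_{BG}\Gamma$ over $U$ with a section over $U_{\rm red}$. Since $Z$ is finite \'etale, the section extends to $U$, uniquely up to a unique isomorphism. By Lemma~\ref{lem:tower}, $\Pi_s\to BG$ therefore factors through $\Gamma$, and so does $\Pi_{V',s}\to BG$ for some $V'\ge V$.

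It remains to bound the image of $\Gamma(k)$ in $\HH^1(k,G)$, and we may assume that there is a point $\gamma\in\Gamma(k)$. It identifies $\Gamma\to BG$ with $BG_1'\to BG_1$, where $G_1$ is an inner form of $G$ and $G_1'\to G_1$ is a $k$-form of $\rho$. In particular $G_1'=S\times T_1$, where $S$ is its derived group, which is simply connected, and $T_1$ is its connected centre.

The connected centre of $G_1$ is $T$, and $T_1\to T$ is surjective with kernel $T_1[n]$. Hence it is an isomorphism $T_1\simeq T$ followed by multiplication by $n$, and it induces the zero map on $\HH^1$. Since $G_1'\to G_1$ factors through $S\times T$, the images of $\HH^1(k,G_1')$ and of $\HH^1(k,S)$ in $\HH^1(k,G_1)$ coincide.
\end{proof}

\begin{corollary}\label{cor:inj}
If $X$ is $2$-aspherical and $k$ is a Kneser field, then $\cS^{\dR}_X\to\cS^{\et}_X$ is injective.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:isogeny}, two elements of $\Pi_s(k)_{\rmq}$ have the same image in every $\Pi_{V,s}(k)\iso$, so they are equal. Apply Lemma~\ref{lem:fibre}.
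\end{proof}

\begin{corollary}\label{cor:ml}
Let $X$ be a $2$-aspherical variety over a number field $k$, and $s$ a Galois section. If $\Pi_{V,s}(k)\neq\emptyset$ for every $V$, then $\Pi_s(k)\neq\emptyset$.
\end{corollary}

\begin{proof}
For $S$ simply connected semisimple, $\HH^1(k,S)$ is the product of the finite sets $\HH^1(k_v,S)$ over the real places $v$ \cite[Theorems 6.6, 6.14]{PR94}. By Proposition~\ref{prop:isogeny}, for fixed $V$ the images of the $\Pi_{V',s}(k)$ in $\Pi_{V,s}(k)\iso$ stabilize to a finite non-empty set. These sets form a projective system, whose limit gives an element $(\xi_V)_V\in\Pi_s(k)_{\rmq}$.

Since $k$ is countable, so is the set of isomorphism classes in $\conn(X)$. Choose a cofinal chain $V_1\le V_2\le\cdots$, a representative of each $\xi_{V_i}$, and an isomorphism between each representative and the image of the next one. These data define a rational point of $\Pi_s$.
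\end{proof}

\section{Results over $p$-adic fields}

\subsection{The Brauer obstruction}

For a variety $Y$ over $k$ and an extension $k'/k$, let
\[b:\pic_Y(k')\to\br(k')\]
be the homomorphism whose kernel consists of the classes of line bundles on $Y_{k'}$. It is compatible with extensions of $k'$, and it is killed by the degree of any closed point of $Y$.

\begin{lemma}\label{lem:brauer}
Assume that $s\in\cS^{\et}_X$ lifts to $\cS^{\dR}_X$. Then $b$ vanishes on $\pic^0_{X_V}(k')$ for every $V$ and every finite extension $k'/k$.
\end{lemma}

\begin{proof}
Let $Y=X_{V,k'}$ and $a\in\pic^0_Y(k')$. Algebraically trivial line bundles admit integrable connections. We can thus find a finite Galois extension $l/k'$ and a line bundle $L$ on $Y_l$ which represents $a$ and has such a connection. For $g\in\gal(l/k')$, choose a $g$-semilinear automorphism $\phi_g$ of $L$. Then $\phi_g\phi_h=c(g,h)\phi_{gh}$, where $c$ is an $l^*$-valued cocycle representing $\pm b(a)$.

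The integrable connections on $L$ form an affine space over $l$. Scalar automorphisms of $L$ fix every connection, so the $\phi_g$ define a semilinear affine action of $\gal(l/k')$ on this space. The barycentre of an orbit is an integrable connection for which all the $\phi_g$ are horizontal.

We obtain a rank one connection on $Y$ twisted by $c$. Equivalently, we obtain a flat morphism from $Y$ to a $\GG_m$-gerbe $\cG$ over $k'$ of class $\pm b(a)$. By adjunction, this gives a flat morphism from $X_V$ to the Weil restriction $R_{k'/k}\cG$, which is an algebraic gerbe over $k$. By Lemmas~\ref{lem:fibre} and~\ref{lem:tower}, $R_{k'/k}\cG$ has a $k$-point. Hence $\cG(k')\neq\emptyset$ and $b(a)=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:padic}}

We use two known results. The first one follows from Tate duality, see \cite{Lic69} for curves and \cite[Lemma 8.2]{Bre24} for torsors.

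\begin{theorem}[Tate, Lichtenbaum]\label{thm:tate}
Let $Y$ be a variety over a $p$-adic field $K$ such that $b$ vanishes on $\pic^0_Y(K)$. If $Y$ is a curve, then $\pic^1_Y(K)\neq\emptyset$. If $Y$ is a torsor under an abelian variety, then $Y(K)\neq\emptyset$.
\end{theorem}

\begin{theorem}[{Bresciani \cite[Proposition 8.6, Theorem 1.4]{Bre24}}]\label{thm:bre-local}
Let $s$ be a Galois section of a hyperbolic curve over a $p$-adic field $K$. If $\pic^1_Y(K)\neq\emptyset$ for every \'etale neighbourhood $Y$ of $s$, then $s$ is geometric.
\end{theorem}

The category $\conn(X)$ does not commute with transcendental base change, so we treat completions of number fields at the same time.

\begin{proposition}\label{prop:local}
Let $K$ be a $p$-adic field and $k\subseteq K$ a dense subfield. Let $X$ be a hyperbolic curve or a torsor under an abelian variety over $k$. If $s\in\cS^{\et}_X$ lifts to $\cS^{\dR}_X$, then its base change $s_K$ is geometric.
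\end{proposition}

\begin{proof}
Fix $V$, and let $A=\pic^0_{X_V}$. If $n$ is the degree of a closed point of $X_V$, the kernel of $b:A(K)\to\br(K)$ contains the open subgroup $nA(K)$.

The points of $A(K)$ defined over finite extensions of $k$ inside $K$ are dense. To see this, choose \'etale coordinates defined over $k$ near a given point, approximate their values by elements of $k$, and apply the inverse function theorem. By Lemma~\ref{lem:brauer}, $b$ vanishes on these points, hence on all of $A(K)$.

If $X$ is a curve, Theorem~\ref{thm:tate} gives $\pic^1_{X_V}(K)\neq\emptyset$ for every $V$. Every \'etale neighbourhood $Y$ of $s_K$ is dominated by some $X_{V,K}$, and the norm map shows that $\pic^1_Y(K)\neq\emptyset$. We conclude by Theorem~\ref{thm:bre-local}.

If $X$ is a torsor under an abelian variety, so is each $X_V$. By Theorem~\ref{thm:tate}, the compact spaces $X_V(K)$ are non-empty. Their projective limit is then non-empty, so $s_K$ is geometric.
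\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:padic}]
The map is injective because $X(k)\to\cS^{\et}_X$ is. Given $\xi\in\cS^{\dR}_X$, Proposition~\ref{prop:local} with $k=K$ provides a point $x\in X(k)$ with the same Galois section as $\xi$. By Corollary~\ref{cor:inj}, $\xi$ is the de Rham section of $x$.
\end{proof}

\section{Exotic fibre functors}

In this section $X$ is a hyperbolic curve over $k$ with a point $x\in X(k)$, and $\pi$ is the group scheme of tensor automorphisms of $\omega_x$. The isomorphism classes of $k$-valued fibre functors on $\conn(X)$ form the set $\HH^1(k,\pi)$. We construct elements of this set by exhibiting retracts of $\pi$.

Write $\Sol$ for the diagonalizable group scheme with character group $\QQ$.

\begin{lemma}\label{lem:quot}
Let $Q$ be either $\Sol$ or a semisimple group over $k$. There is a faithfully flat homomorphism $\pi\to Q$.
\end{lemma}

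\begin{proof}
We use constant connections on trivial bundles, as is customary in differential Galois theory. Choose linearly independent forms $\eta_1,\eta_2\in\HH^0(X,\Omega^1_X)$.

The connections $(\cO_X,d+c\eta_1)$ for $c\in\QQ$ are pairwise non-isomorphic, because global functions on $X$ are constant. They define an injective homomorphism $\QQ\to\operatorname{Hom}(\pi,\GG_m)$, and hence a faithfully flat homomorphism $\pi\to\Sol$.

Now let $Q$ be semisimple. Over $\bar k$, its Lie algebra is generated by two elements \cite{Kur51}. This is a Zariski open condition and $k$ is infinite, so there are generators $A_1,A_2$ defined over $k$. Sending a representation $W$ of $Q$ to
\[(W\otimes\cO_X,\ d+A_1\eta_1+A_2\eta_2)\]
defines a homomorphism $\pi\to Q$.

By Chevalley's theorem, its image is the stabilizer of a line $D$ in some representation $W$. Then $D$ is the fibre at $x$ of a rank one subconnection $M\subseteq W\otimes\cO_X$. A line bundle with a connection has degree $0$, so any non-zero coordinate map $M\to\cO_X$ is an isomorphism. It follows that $M=D\otimes\cO_X$. Since $\eta_1,\eta_2$ are linearly independent, $A_1$ and $A_2$ both preserve $D$. Thus $Q$ preserves $D$, and the image of $\pi$ is $Q$.
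\end{proof}

\begin{lemma}\label{lem:split}
Let $Q$ be either $\Sol$ or a simply connected semisimple group. Every faithfully flat homomorphism $q:P\to Q$ of affine group schemes over $k$ has a homomorphic section.
\end{lemma}

\begin{proof}
Consider the closed subgroups $H\subseteq P$ which are faithfully flat over $Q$, that is, for which $k[Q]\to k[H]$ is injective. This property passes to the intersection of a chain, whose coordinate ring is the inductive limit of the $k[H]$. By Zorn's lemma, there is a minimal such $H$.

Let $G=H/N$ be a quotient of finite type, and $\bar G=Q/q(N)$. If a closed subgroup of $G$ maps onto $\bar G$, its inverse image in $H$ maps onto $Q$. By minimality, no proper closed subgroup of $G$ maps onto $\bar G$. In particular $G$ is connected.

If $Q=\Sol$, then $\bar G$ is a split torus. A maximal $k$-torus of $G$ maps onto $\bar G$, and so does its maximal split subtorus. Hence $G$ is a split torus. It follows that $H$ is diagonalizable. Its character group contains $\QQ$, which is divisible and thus a direct summand. This gives the section.

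If $Q$ is semisimple, so is $\bar G$. The derived group of a Levi subgroup of $G$ maps onto $\bar G$, so $G$ is semisimple. The product of the almost $k$-simple factors of $G$ which are not killed in $\bar G$ also maps onto $\bar G$, so $G\to\bar G$ is an isogeny. For all small enough $N$ we have $\bar G=Q$, and then $G\simeq Q$ because $Q$ is simply connected. Hence $H\to Q$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exotic}]
By Lemmas~\ref{lem:quot} and~\ref{lem:split}, $\Sol$ is a retract of $\pi$, so $\HH^1(k,\Sol)$ injects into $\HH^1(k,\pi)$. The image of $\Sol$ in a finite type quotient of $\pi$ is a split torus. By Hilbert's Theorem 90, all the resulting fibre functors have the same de Rham section as $\omega_x$. If one of them is isomorphic to $\omega_y$, then $x$ and $y$ have the same Galois section, so $y=x$.

An $\Sol$-torsor is the same as a tensor functor $c\mapsto L_c$ from $\QQ$ to one-dimensional vector spaces. Passing to $\coprod_c(L_c\smallsetminus\{0\})$, this is the same as an abelian extension of $\QQ$ by $k^*$. Hence $\HH^1(k,\Sol)=\operatorname{Ext}^1_{\ZZ}(\QQ,k^*)$. A discrete valuation of $k$ makes $\ZZ$ a direct summand of $k^*$, and $\operatorname{Ext}^1_{\ZZ}(\QQ,\ZZ)\simeq\widehat{\ZZ}/\ZZ$ has cardinality $2^{\aleph_0}$.
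\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kneser}]
One implication is Corollary~\ref{cor:inj}. For the other, let $Q$ be a simply connected semisimple group. It is a retract of $\pi$ by Lemmas~\ref{lem:quot} and~\ref{lem:split}. Since $Q$ is of finite type, the identity of $\HH^1(k,Q)$ factors as
\[\HH^1(k,Q)\to\cS^{\dR}_X\to\HH^1(k,Q).\]
Since $Q$ is connected, it maps trivially to every finite quotient of $\pi$. Hence $\HH^1(k,Q)$ injects into the fibre of $\cS^{\dR}_X\to\cS^{\et}_X$ over the Galois section of $x$. If this fibre has one element, $\HH^1(k,Q)$ is trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fg}]
By the preceding proof and the injectivity of $X(k)\to\cS^{\et}_X$, it is enough to show that $k$ is not a Kneser field. Torsors under the split group of type $G_2$ correspond to $3$-fold Pfister forms \cite[\S33]{KMRT98}, so we need an anisotropic one.

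If $k$ is a number field with a real place, take the sum of eight squares. Otherwise $k$ has positive transcendence degree, and it has a discrete valuation whose residue field is finitely generated of characteristic $0$ and smaller transcendence degree. An anisotropic $m$-fold Pfister form over the residue field lifts to a form $\varphi$ over $k$. For a uniformizer $t$, both $\varphi$ and $\varphi\perp t\varphi$ are anisotropic. Every number field has an anisotropic $2$-fold Pfister form, so we conclude by induction on the transcendence degree.
\end{proof}

\section{Results over number fields}

To extend a Selmer section, we need rational points on the gerbes $\Pi_{V,s}$. Let $\Gamma$ be an algebraic gerbe with connected automorphism groups. Passing to their maximal toric quotients gives a morphism $\Gamma\to\Gamma^{\rm tor}$ to a gerbe banded by a torus.

\begin{theorem}[{Borovoi \cite[Proposition 6.5]{Bor93}}]\label{thm:borovoi}
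Let $\Gamma$ be as above over a number field $k$. If $\Gamma(k_v)\neq\emptyset$ for every place $v$ and $\Gamma^{\rm tor}(k)\neq\emptyset$, then $\Gamma(k)\neq\emptyset$.
\end{theorem}

The toric part is handled by the fact that Selmer sections are quasi-sections of the toric fundamental gerbe. We need it in the following form.

\begin{theorem}[{Bresciani \cite[Theorem 1.6]{Bre24}}]\label{thm:bre-global}
Let $Y$ be a hyperbolic curve over a number field $k$ with a Selmer section. Every gerbe over $k$ which is banded by a torus and receives a morphism from $Y$ has a $k$-point.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:nf}]
The implication $(3)\Rightarrow(2)$ is clear, and $(2)\Rightarrow(1)$ is Proposition~\ref{prop:local}.

$(1)\Rightarrow(3)$. Fix $V$. Let $v$ be a finite place. Since $s$ is geometric over $k_v$, the tower $\varprojlim_W X_W$ has a $k_v$-point by \S\ref{sect:fibre}. Hence $X_V(k_v)\neq\emptyset$, and the lift of $s$ to $X_V$ is geometric over $k_v$. In particular, this lift is a Selmer section of $X_V$. At a real place, $X_V(k_v)\neq\emptyset$ by the real section conjecture \cite[Theorem 229]{Sti13}.

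Since $X_V$ maps to $\Pi_{V,s}$, this gerbe has points over all completions of $k$. By Theorem~\ref{thm:bre-global}, $\Pi_{V,s}^{\rm tor}$ has a $k$-point. Theorem~\ref{thm:borovoi} now gives $\Pi_{V,s}(k)\neq\emptyset$. This holds for every $V$, so $\Pi_s(k)\neq\emptyset$ by Corollary~\ref{cor:ml}. A point of $\Pi_s(k)$ is a fibre functor on $\conn(X)$ extending $s$.

If $k$ is totally imaginary, uniqueness follows from Corollary~\ref{cor:inj}.
\end{proof}

\end{document}
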